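\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Non-uniqueness of solutions to curvature problems]{Non-uniqueness of solutions to the Alexandrov--Chern problem and related anisotropic curvature problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge3$ a closed strictly convex hypersurface in $\R^{n+1}$ is not determined up to translation by its mean curvature, regarded as a function of the normal. More generally, for $1\le j\le n-2$, arbitrarily many origin-symmetric real-analytic hypersurfaces can share the same $j$-th mean curvature. For these $j$, this gives a negative answer to the uniqueness question in the problem of Alexandrov and Chern. Next, for $2\le l<k\le n$, we prove that
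\[
\varphi(u)\frac{P_k(W)}{P_l(W)}=f\quad\text{on }\Sn,\qquad W=\nabla^2u+ug_0,
\]
has at most one solution for every $f$ if and only if $r^{k-l}\varphi(r)$ is strictly decreasing. Finally, we show that a positive combination of area measures need not determine a convex body up to translation, which answers the uniqueness part of a question of Firey in the negative.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $M$ be a smooth closed hypersurface in $\R^{n+1}$ which encloses the origin and is strictly convex, meaning that its principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are positive. We parametrize $M$ by its outer unit normal $\nu$, which ranges over the round sphere $(\Sn,g_0,\nabla)$. If $u$ is the support function of $M$, then the principal radii $\lambda_i=1/\kappa_i$ are the eigenvalues of $W=W[u]=\nabla^2u+ug_0$. We write $P_k=\binom nk^{-1}\sigma_k$ for the normalized elementary symmetric functions, with $P_0=1$.

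Fix integers $0\le l<k\le n$ and smooth positive functions $f$ on $\Sn$ and $\varphi$ on $(0,\infty)$. Under the anisotropic expanding flow
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=\frac{1}{f(\nu)}\,\frac{P_k(W)}{P_l(W)}\,\varphi(u)\,u\,\nu,
\end{equation}
the velocity of $M$ is that of a dilation precisely when, after multiplying $f$ by a constant,
\begin{equation}\label{main-eq}
\varphi(u)\frac{P_k(W)}{P_l(W)}=f\quad\text{on }\Sn .
\end{equation}
This paper asks whether $f$ determines the solution. By a solution we always mean a smooth function $u>0$ with $W[u]>0$.

For $l=0$, equation \eqref{main-eq} is the Orlicz--Christoffel--Minkowski problem, and a good deal of uniqueness is known. If $\varphi\equiv1$, the Alexandrov--Fenchel--Jessen theorem says that the solution is unique up to translation, see \cite{Sch14}. Chern \cite{Ch59} proved this by integral formulas. Guan and Xia \cite{GX18} proved uniqueness for $\varphi(r)=r^{1-p}$ with $1<p<k+1$. Li and Wan \cite{LW23} used Chern's formulas to prove it for $k\ge2$ whenever $-k/r<(\log\varphi)'(r)<0$. For $l\ge1$, they proved uniqueness for a large class of isotropic equations, that is, equations without the factor $f(\nu)$. We show that none of the anisotropic results just quoted extends to $l\ge2$.

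\subsection{The Alexandrov--Chern problem}\

When $k=n$, $l=n-j$ and $\varphi\equiv1$, equation \eqref{main-eq} prescribes the $j$-th mean curvature as a function of the normal. After replacing $f$ by $1/f$, it reads
\begin{equation}\label{AC}
P_j(\kappa)=f(\nu).
\end{equation}
This problem goes back to Alexandrov \cite{Al56} and Chern \cite{Ch59}. B. Guan and P. Guan \cite{GG02} proved that a solution exists when $f$ is invariant under a group of isometries without fixed points, in particular when $f$ is even.

Uniqueness up to translation is classical in two cases. For $j=n$ it is Minkowski's theorem. For $n=2$ it follows from Alexandrov's uniqueness theorem for convex surfaces, see \cite{GWZ16}. The linear statement behind that theorem fails in $\R^4$: the function $(x_1^2+x_2^2-x_3^2-x_4^2)/|x|$, discussed in \cite{HNY03}, is homogeneous of degree one and solves a uniformly elliptic equation. That equation is tailored to the example, however, and says nothing about \eqref{AC}. To our knowledge, uniqueness for \eqref{AC} has remained open for all $n\ge3$ and $j<n$.

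\begin{thm}\label{thm-1}
Let $n\ge3$ and $1\le j\le n-2$. For every integer $m$ there is a positive, even, real-analytic function $f$ on $\Sn$ such that \eqref{AC} is satisfied by at least $m$ distinct closed strictly convex hypersurfaces. They are real-analytic and invariant under $O(n-1)\times O(2)$. In particular, they are origin-symmetric, and no two are translates of each other.
\end{thm}

The theorem covers the scalar curvature for $n\ge4$. For the mean curvature it completes the picture.

\begin{cor}\label{cor-1}
The mean curvature, as a function of the normal, determines every smooth closed strictly convex hypersurface in $\R^{n+1}$ up to translation if and only if $n\le2$.
\end{cor}

\subsection{The exact range of uniqueness for curvature quotients}\

The maximum principle gives uniqueness for \eqref{main-eq} when $r^{k-l}\varphi(r)$ is strictly decreasing. For $l=0$, the results of \cite{GX18,LW23} go far beyond this range. For $l\ge2$, nothing lies beyond it.

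\begin{thm}\label{thm-2}
Let $2\le l<k\le n$, and let $\varphi:(0,\infty)\to(0,\infty)$ be smooth. The following are equivalent:
\begin{enumerate}[(i)]
\item the function $r^{k-l}\varphi(r)$ is strictly decreasing;
\item for every smooth $f>0$, equation \eqref{main-eq} has at most one solution;
\item for every smooth even $f>0$, equation \eqref{main-eq} has at most one even solution.
\end{enumerate}
\end{thm}

For $\varphi(r)=r^{1-p}$ we obtain the following. The case $k=n$ is the prescribed $L_p$ curvature problem, whose existence theory was studied in \cite{HI24}. For existence results for general quotients with $p=1$, see \cite{GMZ06}.

\begin{cor}\label{cor-2}
Let $2\le l<k\le n$. For every real $p<k-l+1$ there is a positive, even, real-analytic function $f$ for which
\[
u^{1-p}\frac{P_k(W)}{P_l(W)}=f\quad\text{on }\Sn
\]
has two distinct even real-analytic solutions. For $p>k-l+1$ there is never more than one solution.
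\end{cor}

\begin{rem}
Our method does not decide the case $l=1$, and in particular it does not decide \eqref{AC} for $j=n-1$, $n\ge3$. The hypothesis $l\ge2$ enters in Step 1 of the proof of Proposition \ref{prop-key}.
\end{rem}

\subsection{Combinations of area measures}\

The Alexandrov--Fenchel--Jessen theorem has a second natural extension. The $i$-th area measure $S_i(K,\cdot)$ of a smooth strictly convex body $K$ has density $P_i(W)$. Firey \cite{Fi74} asked which measures have the form $\sum c_iS_i(K,\cdot)$ with $c_i\ge0$, and to what extent such a measure determines $K$. Ivaki \cite{Iv23} proved uniqueness in the even isotropic case. In general uniqueness fails, even when the coefficients are fixed.

\begin{thm}\label{thm-3}
Let $c_1,\dots,c_n\ge0$. Suppose there are indices $1\le l$ and $l+2\le k\le n$ such that $c_l,c_k>0$ and $c_i=0$ for $l<i<k$. Then there are distinct origin-symmetric convex bodies $K,K'\subset\R^{n+1}$, with real-analytic strictly convex boundaries, such that
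\[
\sum_{i=1}^nc_iS_i(K,\cdot)=\sum_{i=1}^nc_iS_i(K',\cdot).
\]
\end{thm}

For example, $S_1+S_3$ does not determine a convex body in $\R^4$ up to translation.

The main new ingredient is Proposition \ref{prop-key}. It provides hypersurfaces on which the linearization of \eqref{main-eq} has arbitrarily many eigenvalues close to the value given by dilations. Each is generated by a plane curve. Near the cylinder $\mathbb{S}^{n-2}\times\R^2$ there is one distance from the axis at which the first order terms of the linearized operator cancel, to leading order, for a whole interval of normals. We place many short, nearly straight pieces of the curve at that distance, and each piece contributes one eigenvalue.

The passage from eigenvalues to solutions uses classical ideas, namely bifurcation at a simple eigenvalue \cite{CR71} and Rabinowitz's continuation of branches with a fixed number of zeros \cite{Ra71}. A degenerate linearization has also been used to prove non-uniqueness for the $L_p$ Minkowski problem, see for instance \cite{JLW15}.

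Section \ref{sec:2} describes the invariant hypersurfaces, their linearized operators and the two bifurcation results we need. Section \ref{sec:3} contains the main construction and the proof of Theorem \ref{thm-2}. Theorem \ref{thm-1} is proved in Section \ref{sec:4}, and Theorem \ref{thm-3} in Section \ref{sec:5}.

\section{Preliminaries}\label{sec:2}

\subsection{Curvature functions}\

A smooth positive symmetric function $F$ on the positive cone of $\R^n$ is called \emph{elliptic} if all its first partial derivatives are positive. We regard $F$ also as a function of positive definite matrices, and write $F^{\alpha\beta}=\partial F/\partial W_{\alpha\beta}$. The quotients $P_k/P_l$ with $l<k$ are elliptic, and $(P_k/P_l)^{1/(k-l)}$ is concave, see \cite[Chapter 15]{Li96}. Since $P_i(\lambda)=P_{n-i}(\kappa)/P_n(\kappa)$, we have
\begin{equation}\label{dual}
\frac{P_k(\lambda)}{P_l(\lambda)}=\frac{P_{n-k}(\kappa)}{P_{n-l}(\kappa)}.
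\end{equation}

We use standard elliptic regularity without further comment. A $C^{2,\gamma}$ solution of a smooth elliptic equation is smooth \cite{GT01}, and it is real-analytic if the equation is \cite{Mo58}.

\subsection{Invariant hypersurfaces}\

Let $a,b\ge1$ with $a+b=n-1$, and let $G=O(a+1)\times O(b+1)$. Write points of $\Sn$ as $(\cos t\,\omega,\sin t\,\omega')$, where $\omega\in\mathbb{S}^a$, $\omega'\in\mathbb{S}^b$ and $0\le t\le\pi/2$. Smooth $G$-invariant functions on $\Sn$ correspond to smooth functions of $t$ that are even about both endpoints. Since $-I\in G$, they are even functions on $\Sn$. For such a function $u$, the matrix $W[u]$ is diagonal in a frame independent of $u$, with eigenvalues
\begin{equation}\label{radii}
\lambda_0=u''+u,\qquad \lambda_1=u-u'\tan t,\qquad \lambda_2=u+u'\cot t
\end{equation}
of multiplicities $1$, $a$ and $b$. Note that $\lambda_2=\lambda_0$ at $t=0$ and $\lambda_1=\lambda_0$ at $t=\pi/2$.

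Fix $\gamma\in(0,1)$. Let $\mathcal X$ and $\mathcal Y$ be the spaces of invariant functions in $C^{2,\gamma}(\Sn)$ and $C^{\gamma}(\Sn)$, and set
\[
\U=\{u\in\mathcal X:\ u>0,\ W[u]>0\}.
\]
This set is open and convex.

\begin{lem}\label{lem-profile}
Let $\lambda_0$ be a smooth positive function on $[0,\pi/2]$ which equals $1$ near both endpoints. Put
\[
x(t)=\int_t^{\pi/2}\lambda_0(\vartheta)\sin\vartheta\,d\vartheta,\qquad
y(t)=\int_0^t\lambda_0(\vartheta)\cos\vartheta\,d\vartheta,\qquad u=x\cos t+y\sin t .
\]
Then $u$ is a smooth element of $\U$, with radii $\lambda_0$, $\lambda_1=x/\cos t$ and $\lambda_2=y/\sin t$.
\end{lem}

\begin{proof}
We have $u'=-x\sin t+y\cos t$ and $u''+u=\lambda_0$, which gives the radii. Near $t=0$ we have $u=1+C\cos t$, and near $t=\pi/2$ we have $u=1+C'\sin t$, with constants $C,C'$. So $u$ is smooth on $\Sn$. The function $u$ and the three radii are clearly positive.
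\end{proof}

\subsection{The linearized operator}\

Consider an operator on invariant functions of the form
\begin{equation}\label{L}
Lv=A_0v''+(bA_2\cot t-aA_1\tan t)v'+cv .
\end{equation}
Here $c$ and $A_0,A_1,A_2>0$ are smooth invariant functions, with $A_2=A_0$ at $t=0$ and $A_1=A_0$ at $t=\pi/2$. Define $\rho>0$ on $(0,\pi/2)$, up to a constant factor, by
\begin{equation}\label{rho}
(\log\rho)'=\frac{bA_2\cot t-aA_1\tan t}{A_0}.
\end{equation}
The endpoint conditions imply that $\rho=e^\psi\cos^at\,\sin^bt$ with a smooth invariant function $\psi$. Hence
\begin{equation}\label{SL}
Lv=\frac{A_0}{\rho}(\rho v')'+cv=A_0e^{-\psi}\operatorname{div}(e^\psi\nabla v)+cv .
\end{equation}

\begin{lem}\label{lem-SL}
Let $L$ be as above, and let $u$ be a smooth positive invariant function.
\begin{enumerate}[(i)]
\item A nonzero invariant solution of $Lv=0$ does not vanish at $t=0$ or $t=\pi/2$, and its zeros in $(0,\pi/2)$ are simple.
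\item The operator $uL$ is self-adjoint with respect to $\rho\,dt/(uA_0)$. Its eigenvalues on invariant functions form a sequence $\mu_0>\mu_1>\cdots\to-\infty$. They are simple, and the eigenfunction of $\mu_i$ has exactly $i$ zeros in $(0,\pi/2)$.
\item Let $g_1,\dots,g_{J+1}$ be nonzero smooth functions with disjoint compact supports in $(0,\pi/2)$. Then $\mu_J\ge\min_i\mathcal R(g_i)$, where
\begin{equation}\label{Ray}
\mathcal R(g)=\frac{\int (Lu)\,g^2\,uA_0^{-1}\rho\,dt-\int (g')^2u^2\rho\,dt}{\int g^2\,uA_0^{-1}\rho\,dt}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) Integrating $(\rho v')'=-\rho cv/A_0$ from $0$ gives $|v'(t)|\le Ct\max_{[0,t]}|v|$ for small $t$. So $v(0)=0$ forces $v\equiv0$. The other endpoint is treated in the same way, and in the interior the equation is a regular ODE.

(ii) By \eqref{SL}, $uL$ is the restriction of a self-adjoint elliptic operator on $\Sn$. So its spectrum is discrete and given by the min-max principle. By (i), applied to $L-\mu/u$, an eigenfunction is determined by its value at $t=0$. This gives simplicity. The eigenfunction of $\mu_i$ has at most $i$ zeros, by Courant's nodal domain argument. Since $\rho$ vanishes at both endpoints, Sturm comparison places a zero of the next eigenfunction in each of its nodal intervals. So the number of zeros is exactly $i$.

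(iii) For $v=ug$ we have
\[
Lv=(Lu)g+\frac{A_0}{u\rho}(u^2\rho g')'.
\]
Thus $\mathcal R(g)$ is the Rayleigh quotient of $ug$. Apply the min-max principle to the span of the functions $ug_i$.
\end{proof}

Now let $F$ be elliptic, and define the smooth map
\[
\mathcal F:\U\to\mathcal Y,\qquad \mathcal F(u)=\log F(W[u])+\log\varphi(u).
\]
Its derivative $L_u=D\mathcal F(u)$ is Fredholm of index zero. If $u$ is smooth, then by \eqref{radii} the operator $L_u$ has the form \eqref{L}. The coefficient $A_i$ is the partial derivative of $\log F$ with respect to one of the variables whose value is $\lambda_i$. The endpoint conditions hold because $F$ is symmetric. We denote by $\mu_i(u)$ the eigenvalues of $uL_u$.

If $F$ is homogeneous of degree $d$, then
\begin{equation}\label{Luu}
L_uu=d+\frac{u\varphi'(u)}{\varphi(u)}.
\end{equation}
On the unit sphere, $L_1=A(\Delta+n)+\varphi'(1)/\varphi(1)$ with a constant $A>0$. There is one invariant spherical harmonic in each even degree, so
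\begin{equation}\label{sphere}
\mu_i(1)=A\big(n-2i(2i+n-1)\big)+\frac{\varphi'(1)}{\varphi(1)}.
\end{equation}

\subsection{Bifurcation}\

\begin{lem}\label{lem-local}
Suppose that $u\in\U$ is real-analytic and $\mu_J(1)<0<\mu_J(u)$ for some $J$. Then there are distinct smooth functions $u_*,u_{**}\in\U$ with $\mathcal F(u_*)=\mathcal F(u_{**})$. If $F$ and $\varphi$ are real-analytic, so are $u_*$ and $u_{**}$.
\end{lem}

\begin{proof}
For $0\le\tau\le1$ put $u_\tau=1-\tau+\tau u\in\U$. Let $w_\tau$ be the eigenfunction of $\mu_J(u_\tau)$ with $w_\tau(0)=1$. Since the eigenvalue is simple, both depend continuously on $\tau$. Consider
\[
\Phi(\tau,\varepsilon,w,\mu)=u_\tau\int_0^1D\mathcal F(u_\tau+r\varepsilon w)\,w\,dr-\mu w,
\qquad w\in\mathcal X,\quad w(0)=1 .
\]
It vanishes at $(\tau,0,w_\tau,\mu_J(u_\tau))$, where its derivative in $(w,\mu)$ is
\[
(\dot w,\dot\mu)\mapsto\big(u_\tau L_{u_\tau}-\mu_J(u_\tau)\big)\dot w-\dot\mu\,w_\tau,\qquad \dot w(0)=0 .
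\]
The operator in parentheses has kernel $\R w_\tau$, and its range is the orthogonal complement of $w_\tau$. So this derivative is an isomorphism onto $\mathcal Y$.

By the implicit function theorem and the compactness of $[0,1]$, for all small $|\varepsilon|$ there are continuous functions $w(\tau,\varepsilon)$ and $\mu(\tau,\varepsilon)$ which solve $\Phi=0$ and reduce to $w_\tau$ and $\mu_J(u_\tau)$ at $\varepsilon=0$. Fix $\varepsilon>0$ so small that $\mu(0,\varepsilon)<0<\mu(1,\varepsilon)$. Then $\mu(\tau,\varepsilon)=0$ for some $\tau$. For this $\tau$, the equation $\Phi=0$ says that $u_*=u_\tau$ and $u_{**}=u_\tau+\varepsilon w(\tau,\varepsilon)$ have the same image under $\mathcal F$. The function $u_*$ is real-analytic, and the regularity of $u_{**}$ follows from the equation.
\end{proof}

We also need Rabinowitz's global bifurcation theorem \cite{Ra71}, in the form for Fredholm maps given by Pejsachowicz and Rabier \cite{PR98} and by Shi and Wang \cite[Theorem 4.3]{SW09}.

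\begin{thm}[\cite{PR98,SW09}]\label{thm-global}
Let $I$ be an open interval, $\U$ an open connected subset of a Banach space, and $u\in\U$. Let $\Phi(\Lambda,w)$ be a smooth map from $I\times\U$ to a Banach space. Assume that $\Phi(\Lambda,u)=0$ for all $\Lambda$, and that $D_w\Phi$ is everywhere Fredholm of index zero. Assume also that for some $\Lambda_*\in I$ and $v\ne0$,
\[
\ker D_w\Phi(\Lambda_*,u)=\R v,\qquad D_\Lambda D_w\Phi(\Lambda_*,u)v\notin\operatorname{range}D_w\Phi(\Lambda_*,u).
\]
Let $\Sigma$ be the closure in $I\times\U$ of the set of zeros of $\Phi$ with $w\ne u$. Then $(\Lambda_*,u)\in\Sigma$. The connected component of $\Sigma$ through this point either is not compact, or contains a point $(\Lambda,u)$ with $\Lambda\ne\Lambda_*$.
\end{thm}

\section{Proof of Theorem \ref{thm-2}}\label{sec:3}

In this section and the next we take $(a,b)=(n-2,1)$ and $F=P_k/P_l$, where $2\le l<k\le n$.

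\begin{prop}\label{prop-key}
For every $J\ge1$ and $\delta>0$ there is a real-analytic $u\in\U$ such that
\[
\mu_J(u)>k-l+\frac{\varphi'(1)}{\varphi(1)}-\delta .
\]
\end{prop}

\begin{proof}
\emph{Step 1. The curvature function near the cylinder.}
Let
\[
E(\kappa)=\log\sigma_{n-l}(\kappa)-\log\sigma_{n-k}(\kappa).
\]
By \eqref{dual}, $\log F=-E+\text{const}$. Therefore
\begin{equation}\label{AE}
A_i=\kappa_i^2\,\frac{\partial E}{\partial\kappa_i},\qquad \kappa_i=1/\lambda_i,\quad i=0,1,2,
\end{equation}
where the derivative is again taken with respect to a single variable.

Let $\kappa^*$ have $n-2$ entries equal to $1$ and two entries equal to $0$. For $0\le i\le n-2$ we have $\sigma_i(\kappa^*)=\binom{n-2}{i}>0$, and the derivative of $\log\sigma_i$ at $\kappa^*$ with respect to a zero entry is $i/(n-1-i)$. Since $l\ge2$, this applies to both $i=n-l$ and $i=n-k$. So $E$ is smooth near $\kappa^*$, and its derivative at $\kappa^*$ with respect to either zero entry is
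\[
e_0=\frac{n-l}{l-1}-\frac{n-k}{k-1}=\frac{(n-1)(k-l)}{(k-1)(l-1)}>0 .
\]
By Euler's identity, its derivative $e_1$ with respect to a unit entry satisfies $(n-2)e_1=k-l$. Set
\[
y_0=\sqrt{e_0/(k-l)}.
\]

\emph{Step 2. The generating curve.}
Let $N$ be a large number, to be chosen below, and let $I=[1,J+2]$. Choose a smooth function $\eta\ge0$ with compact support in $(0,\infty)$ which is positive on $I$ and satisfies
\begin{equation}\label{eta}
\begin{gathered}
\int_0^1\eta=y_0,\qquad \int_I\eta\le\frac1N,\qquad \int_I\eta^2\le2(J+1)N,\\
\int_{i+1/3}^{i+2/3}\eta^2\ge N\quad\text{for } i=1,\dots,J+1 .
\end{gathered}
\end{equation}
On $I$, it suffices to add to a small positive function one narrow spike in each of the $J+1$ middle intervals. Indeed, a spike of height $h$ and width comparable to $N/h^2$ contributes about $N$ to $\int\eta^2$, but only about $N/h$ to $\int\eta$.

Put $Y(s)=\int_0^s\eta$. On $I$ we have $y_0\le Y\le y_0+1/N$, and hence
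\begin{equation}\label{Y}
|Y^{-2}-y_0^{-2}|\le\frac{2}{Ny_0^3}.
\end{equation}
For small $\varepsilon>0$, let $u\in\U$ be given by Lemma \ref{lem-profile} with
\[
\lambda_0(t)=1+\varepsilon^{-1}\eta(t/\varepsilon).
\]

\emph{Step 3. The limit $\varepsilon\to0$.}
Write $t=\varepsilon s$. All limits in this step are taken with $\eta$ fixed, and they are uniform for $s\in I$. We have
\begin{gather*}
x=\cos t+\int_s^\infty\eta(r)\sin(\varepsilon r)\,dr\to1,\\
y=\sin t+\int_0^s\eta(r)\cos(\varepsilon r)\,dr\to Y(s).
\end{gather*}
Consequently
\[
u\to1,\qquad \frac{\kappa_0}{\varepsilon}\to\frac1\eta,\qquad
\kappa_1=\frac{\cos t}{x}\to1,\qquad \frac{\kappa_2}{\varepsilon}=\frac{\sin t}{\varepsilon y}\to\frac sY .
\]
In particular the principal curvatures tend to $\kappa^*$, and \eqref{AE} gives
\begin{equation}\label{Alim}
\frac{A_0}{\varepsilon^2}\to\frac{e_0}{\eta^2},\qquad A_1\to e_1,\qquad
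\frac{A_2}{\varepsilon^2}\to\frac{e_0s^2}{Y^2}.
\end{equation}
Substituting in \eqref{rho} and using $(n-2)e_1/e_0=y_0^{-2}$, we obtain
\[
\frac{d}{ds}\log\rho=\frac{\varepsilon A_2\cot t-(n-2)\varepsilon A_1\tan t}{A_0}
\longrightarrow s\,\eta^2\big(Y^{-2}-y_0^{-2}\big).
\]
Normalize $\rho$ to equal $1$ at $s=1$. Then $\rho$ converges on $I$ to a positive function $\rho_\infty$. By \eqref{eta} and \eqref{Y},
\begin{equation}\label{osc}
\max_I\log\rho_\infty-\min_I\log\rho_\infty\le C_J:=4(J+1)(J+2)y_0^{-3}.
\end{equation}
The constant $C_J$ does not depend on $N$.

\emph{Step 4. Test functions.}
Take a smooth function $\chi$ with compact support in $(0,1)$ such that $\chi=1$ on $[1/3,2/3]$ and $|\chi'|\le4$. The functions
\[
g_i(t)=\chi(t/\varepsilon-i),\qquad i=1,\dots,J+1,
\]
have disjoint supports. By \eqref{Alim}, \eqref{osc} and \eqref{eta},
\[
\lim_{\varepsilon\to0}\frac{\int(g_i')^2u^2\rho\,dt}{\int g_i^2\,uA_0^{-1}\rho\,dt}
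=e_0\,\frac{\int\chi'(s-i)^2\rho_\infty\,ds}{\int\chi(s-i)^2\eta^2\rho_\infty\,ds}
\le\frac{16e_0e^{C_J}}{N}.
\]
By \eqref{Luu}, $L_uu\to k-l+\varphi'(1)/\varphi(1)$ uniformly on these supports. Choose first $N>16e_0e^{C_J}/\delta$, and then $\varepsilon$ small. This gives
\[
\mathcal R(g_i)>k-l+\frac{\varphi'(1)}{\varphi(1)}-\delta,\qquad i=1,\dots,J+1 .
\]

With the $g_i$ fixed, these quotients depend continuously on $u$ in the $C^2$ norm. So the inequalities persist when $u$ is replaced by a sufficiently long partial sum of its expansion in spherical harmonics. Such a sum is a real-analytic element of $\U$. Lemma \ref{lem-SL}(iii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2} and Corollary \ref{cor-2}]
Write $q(r)=r^{k-l}\varphi(r)$.

Assume (i), and let $u_1,u_2$ be two solutions. Let $\tau=\max u_1/u_2$. At a point where the maximum is attained, $u_1=\tau u_2$ and $W[u_1]\le\tau W[u_2]$. At that point,
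\[
\varphi(u_2)F(W[u_2])=\varphi(u_1)F(W[u_1])\le\tau^{k-l}\varphi(\tau u_2)F(W[u_2]).
\]
So $q(u_2)\le q(\tau u_2)$, and hence $\tau\le1$. Exchanging $u_1$ and $u_2$ gives (ii). Clearly (ii) implies (iii).

Suppose now that (i) fails. If $q$ is constant on an interval, then all centred spheres with radii in that interval solve \eqref{main-eq} with the same constant $f$. Otherwise $q'(r_0)>0$ for some $r_0$. After replacing $u$ by $u/r_0$ and $\varphi$ by $\varphi(r_0\,\cdot)$, we may assume $r_0=1$. Then
\[
k-l+\frac{\varphi'(1)}{\varphi(1)}>0 .
\]
By \eqref{sphere} we can choose $J\ge1$ with $\mu_J(1)<0$. Proposition \ref{prop-key} gives a real-analytic $u\in\U$ with $\mu_J(u)>0$. Lemma \ref{lem-local} then provides two distinct even solutions of \eqref{main-eq} with $f=e^{\mathcal F(u_*)}$. Hence (iii) fails.

For $\varphi(r)=r^{1-p}$ we have $q(r)=r^{k-l+1-p}$. If $p<k-l+1$, the last case applies, and $f$ and both solutions are real-analytic. If $p>k-l+1$, then (i) holds.
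\end{proof}

\section{Proof of Theorem \ref{thm-1}}\label{sec:4}

Take $k=n$, $l=n-j$ and $\varphi\equiv1$, and let $m\ge1$. By Proposition \ref{prop-key} there is a real-analytic $u\in\U$ with $\mu_m(u)>0$. We fix this $u$ and write $\mu_i=\mu_i(u)$. By \eqref{Luu}, $u$ is itself a positive eigenfunction of $uL_u$ with eigenvalue $j$. Therefore
\begin{equation}\label{order}
j=\mu_0>\mu_1>\dots>\mu_m>0 .
\end{equation}

Let $\Theta=(P_n/P_{n-j})^{1/j}$. This function is concave and homogeneous of degree one, with $\Theta(I)=1$ and $\Theta(\lambda)^{-j}=P_j(\kappa)$. Put $\theta=\Theta(W[u])$. We study the equations
\begin{equation}\label{hom}
\Theta(W[w])=\theta\Big(1-\Lambda+\Lambda\frac wu\Big),\qquad w\in\U,\quad 0\le\Lambda\le1 .
\end{equation}
Each of them has the solution $w=u$. For $\Lambda=0$, equation \eqref{hom} is \eqref{AC} with $f=\theta^{-j}$. We shall follow $m$ branches of solutions down to $\Lambda=0$.

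The first step is an a priori estimate. The bound on $\tr W$ is obtained as in \cite{GG02}.

\begin{lem}\label{lem-apriori}
Let $(\Lambda,w)$ solve \eqref{hom}, and suppose that $w=u$ at some point. Then
\[
c\le w\le C,\qquad cg_0\le W[w]\le Cg_0,\qquad \|w\|_{C^4(\Sn)}\le C,
\]
where $c,C>0$ depend only on $n$, $j$ and $u$.
\end{lem}

\begin{proof}
Write $W=W[w]$, and let $h$ be the right-hand side of \eqref{hom}. Let $R=\max w=w(z_1)$ and $R_-=\min w$. By hypothesis,
\begin{equation}\label{RR}
R_-\le\max u,\qquad R\ge\min u .
\end{equation}
Since $w$ is the support function of an origin-symmetric convex body, we have
\[
|\nabla w|\le R,\qquad \Delta w\ge-nR,\qquad w(z)\ge R|\langle z,z_1\rangle|.
\]
Moreover, for every unit speed great circle $\zeta$, integration by parts gives
\begin{equation}\label{width}
2w(\zeta(0))=w(\zeta(0))+w(\zeta(\pi))=\int_0^\pi W(\dot\zeta,\dot\zeta)\sin\vartheta\,d\vartheta .
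\end{equation}

The Codazzi tensor $W$ satisfies
\[
\nabla_\alpha\nabla_\beta\tr W=\Delta W_{\alpha\beta}-nW_{\alpha\beta}+(\tr W)\delta_{\alpha\beta}.
\]
Concavity and homogeneity of $\Theta$ give
\[
\Theta^{\alpha\beta}\Delta W_{\alpha\beta}\ge\Delta h,\qquad
\Theta^{\alpha\beta}W_{\alpha\beta}=h,\qquad \sum_\alpha\Theta^{\alpha\alpha}\ge1 .
\]
At a maximum point of $\tr W$ we conclude that $0\ge\Delta h-nh+\tr W$. Since $h=(1-\Lambda)\theta+\Lambda(\theta/u)w$, the bounds on $\nabla w$ and $\Delta w$ yield
\begin{equation}\label{trW}
\tr W\le C_1(1+\Lambda R)\quad\text{on }\Sn,
\end{equation}
with a constant $C_1\ge1$.

We claim that $h\ge cw$. This is clear if $\Lambda\ge1/(2C_1)$. Otherwise \eqref{width} and \eqref{trW} give $R\le C_1(1+\Lambda R)\le C_1+R/2$. So $R\le2C_1$ and $h\ge\theta/2\ge cw$.

By \eqref{RR} and \eqref{trW}, the largest eigenvalue of $W$ satisfies $\lambda_{\max}\le CR$. Also,
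\[
h^{-j}=P_j(\kappa)\ge\binom nj^{-1}\lambda_{\min}^{-1}\lambda_{\max}^{1-j}.
\]
Hence
\begin{equation}\label{lmin}
\lambda_{\min}(z)\ge c\,w(z)^jR^{1-j}\ge cR\,|\langle z,z_1\rangle|^j .
\end{equation}
Apply \eqref{width} to a great circle which starts at a minimum point of $w$ and passes through $z_1$. By \eqref{lmin},
\[
2R_-\ge cR\,\min_{\vartheta_1}\int_0^\pi|\cos(\vartheta-\vartheta_1)|^j\sin\vartheta\,d\vartheta\ge c'R .
\]
Together with \eqref{RR}, this gives $c\le w\le C$. Then \eqref{trW} and the first inequality in \eqref{lmin} give the bounds on $W$. Equation \eqref{hom} is now uniformly elliptic and concave, so the Evans--Krylov and Schauder estimates \cite{GT01} give the $C^4$ bound.
\end{proof}

Next we count zeros. If $(\Lambda,w)$ solves \eqref{hom}, then $v=w-u$ solves the linear equation
\begin{equation}\label{diff}
\Big(\int_0^1\Theta^{\alpha\beta}(W[u+rv])\,dr\Big)W[v]_{\alpha\beta}-\Lambda\frac\theta u\,v=0 .
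\end{equation}
This equation has the form \eqref{L}. For $w\ne u$, let $Z(w)$ be the number of zeros of $v$ in $(0,\pi/2)$. By Lemma \ref{lem-SL}(i), these zeros are simple, and $v$ does not vanish at the endpoints.

\begin{lem}\label{lem-nodal}
Let $(\Lambda^r,w^r)$ be a sequence of solutions of \eqref{hom} with $w^r\ne u$, converging in $[0,1]\times\U$ to $(\Lambda,w)$.
\begin{enumerate}[(i)]
\item If $w\ne u$, then $Z(w^r)=Z(w)$ for large $r$.
\item If $w=u$, then $j\Lambda=\mu_i$ for some $i\ge0$, and $Z(w^r)=i$ for large $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $C^1$ convergence and the properties of the zeros just noted.

For (ii), put $v^r=(w^r-u)/\max|w^r-u|$. By \eqref{diff} and the Schauder estimates, the sequence $v^r$ is bounded in $\mathcal X$. Since $\theta=F(W[u])^{1/j}$, the operators in \eqref{diff} converge to
\begin{equation}\label{lin}
\frac{\theta}{ju}\big(uL_u-j\Lambda\big).
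\end{equation}
So every subsequence of $v^r$ has a further subsequence converging in $C^2$ to an eigenfunction of $uL_u$ with eigenvalue $j\Lambda$. The assertion follows from Lemma \ref{lem-SL}(i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Let $\Phi(\Lambda,w)$ be the difference of the two sides of \eqref{hom}, defined on $(0,1)\times\U$. Its derivative $D_w\Phi$ is elliptic, hence Fredholm of index zero. At $(\Lambda,u)$ it is the operator \eqref{lin}.

Fix $i\in\{1,\dots,m\}$ and let $\Lambda_i=\mu_i/j$. By \eqref{order}, $\Lambda_i\in(0,1)$. The kernel of $D_w\Phi(\Lambda_i,u)$ is spanned by the eigenfunction $v_i$ of $\mu_i$. Since $uL_u$ is self-adjoint, $v_i$ is not in the range of $uL_u-\mu_i$. Therefore
\[
D_\Lambda D_w\Phi(\Lambda_i,u)v_i=-\theta v_i/u
\]
is not in the range of $D_w\Phi(\Lambda_i,u)$, and Theorem \ref{thm-global} applies. Let $\mathcal C_i$ be the component of $\Sigma$ through $(\Lambda_i,u)$.

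By Lemma \ref{lem-nodal}, every point of $\Sigma$ with $w=u$ has the form $(\mu_{i'}/j,u)$. If we assign the value $i'$ to this point, then $Z$ becomes a locally constant function on $\Sigma$. Hence $Z\equiv i$ on $\mathcal C_i$. In particular, $(\Lambda_i,u)$ is the only point of $\mathcal C_i$ with $w=u$. By Theorem \ref{thm-global}, $\mathcal C_i$ is not compact.

Since $i\ge1$, Lemma \ref{lem-apriori} applies at every point of $\mathcal C_i$. It shows that $\mathcal C_i$ is relatively compact in $[0,1]\times\U$. As $\mathcal C_i$ is closed in $(0,1)\times\U$, some sequence in $\mathcal C_i$ converges to a solution $(\Lambda,w_i)$ of \eqref{hom} with $\Lambda\in\{0,1\}$. We have $w_i\ne u$, because otherwise Lemma \ref{lem-nodal}(ii) would give $\mu_i\in\{0,j\}$, contrary to \eqref{order}. Thus $Z(w_i)=i$.

Suppose that $\Lambda=1$, and let $\tau=\max w_i/u$. For $\Lambda=1$ equation \eqref{hom} is homogeneous, so $\tau u$ is also a solution. The function $w_i-\tau u$ is non-positive, vanishes somewhere and solves a linear elliptic equation. By the strong maximum principle, $w_i=\tau u$. Since $w_i\ne u$, the difference $w_i-u$ then has no zeros, which is a contradiction.

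Hence $\Lambda=0$, and $w_i$ solves \eqref{AC} with the even real-analytic function $f=\theta^{-j}$. The functions $u,w_1,\dots,w_m$ are distinct, because $w_i-u$ has exactly $i$ zeros. They are real-analytic and invariant under $O(n-1)\times O(2)$. Distinct origin-symmetric bodies are never translates of each other, so the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm-3}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm-3}]
Take $F=\sum_ic_iP_i$, which is elliptic, and $\varphi\equiv1$. Let $(a,b)=(l,n-l-1)$. Both numbers are positive, since $1\le l\le n-2$. By \eqref{sphere}, $\mu_1(1)<0$. In view of Lemma \ref{lem-local}, it suffices to find a real-analytic $u\in\U$ with $\mu_1(u)>0$.

Let $V_i$ denote the intrinsic volumes. If $K$ has support function $u$, then by \cite[Chapter 5]{Sch14},
\[
\Psi(K):=\sum_{i=1}^n\frac{c_i}{i+1}\int_{\Sn}uP_i(W[u])\,d\sigma=\sum_{i=1}^n\beta_iV_{i+1}(K),
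\]
where each $\beta_i$ is a positive multiple of $c_i$. By the symmetry of mixed volumes, the second derivative of $\Psi$ at $u$ is the symmetric bilinear form
\[
Q_u(v,v')=\int_{\Sn}v'F^{\alpha\beta}W[v]_{\alpha\beta}\,d\sigma=\int_{\Sn}v'\,(uL_uv)\,\frac Fu\,d\sigma .
\]
So $uL_u$ is self-adjoint with respect to $(F/u)\,d\sigma$. By the min-max principle, $\mu_1(u)>0$ as soon as $Q_u$ is positive definite on a two-dimensional space of invariant functions.

Let $D_1$ and $D_2$ be the unit balls of the two factors in $\R^{n+1}=\R^{l+1}\times\R^{n-l}$. The product formula for intrinsic volumes gives
\[
\Pi(x,y):=\Psi(xD_1+yD_2)=\sum_{i=1}^n\beta_i\sum_{r+s=i+1}V_r(D_1)V_s(D_2)\,x^ry^s .
\]
This polynomial has degree $l+1$ in $x$. Put $d=k-l$, so that $2\le d\le n-l$. By the hypothesis on the coefficients, the leading coefficient of $\Pi$ in $x$ is
\[
g(y)=V_{l+1}(D_1)\sum_{s=0}^{n-l}\beta_{l+s}V_s(D_2)\,y^s=\gamma_0+\gamma_1y^d+O(y^{d+1}),
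\]
with $\gamma_0,\gamma_1>0$. For fixed $y>0$ and $x\to\infty$,
\[
\frac1{x^{l+1}}\begin{pmatrix}x^2\Pi_{xx}&x\Pi_{xy}\\ x\Pi_{xy}&\Pi_{yy}\end{pmatrix}
\longrightarrow\begin{pmatrix}l(l+1)g&(l+1)g'\\ (l+1)g'&g''\end{pmatrix}.
\]
As $y\to0$, the product $gg''$ is positive and comparable to $y^{d-2}$, whereas $(g')^2=O(y^{2d-2})$. So the limiting matrix is positive definite for small $y>0$. We may therefore fix $x,y>0$ at which the Hessian of $\Pi$ is positive definite.

Finally, approximate $D_1$ and $D_2$ by the invariant ellipsoids $D_1^\varepsilon$ and $D_2^\varepsilon$ with support functions
\[
u_1=(\cos^2t+\varepsilon\sin^2t)^{1/2},\qquad u_2=(\varepsilon\cos^2t+\sin^2t)^{1/2}.
\]
The coefficients of the polynomial $\Psi(xD_1^\varepsilon+yD_2^\varepsilon)$ are linear combinations of mixed volumes, so they converge to those of $\Pi$ as $\varepsilon\to0$. For small $\varepsilon$, its Hessian at the chosen point $(x,y)$ is still positive definite. This means that $Q_u$ is positive definite on the span of $u_1$ and $u_2$, where $u=xu_1+yu_2$. This $u$ is a real-analytic element of $\U$, and $\mu_1(u)>0$ as required.
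\end{proof}

\end{document}
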